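# The Baum–Connes conjecture for mapping class groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Baum–Connes conjecture for mapping class groups, for all hierarchically hyperbolic groups, and for all their subgroups. More generally, we prove it for every subgroup with rapid decay of a group acting properly and coboundedly on an injective metric space.

## 1. Introduction

The Baum–Connes conjecture for a countable group $\Gamma$ asserts that the assembly map
$$\mu_\Gamma:K_*^{\rm top}(\Gamma)\to K_*(C_r^*\Gamma)$$
is an isomorphism. This paper concerns the conjecture without coefficients.

**Theorem 1.** *The mapping class group of an orientable surface of finite type, and each of its subgroups, satisfies the Baum–Connes conjecture.*

A metric space $X$ is *injective* if every 1-Lipschitz map to $X$ from a subset of a metric space has a 1-Lipschitz extension to the whole space. Proper actions on metric spaces are understood to be metrically proper.

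**Theorem 2.** *Let $G$ act properly and coboundedly by isometries on an injective metric space, and let $\Gamma\le G$. Then $\mu_\Gamma$ is injective. If $\Gamma$ has the rapid decay property (RD), then $\mu_\Gamma$ is an isomorphism.*

**Corollary 3.** *If a finite-index subgroup of $\Gamma$ embeds in a hierarchically hyperbolic group, then $\Gamma$ satisfies the Baum–Connes conjecture. If $\Gamma$ is also torsion-free, then $C_r^*\Gamma$ has no idempotents other than $0$ and $1$.*

For example, Torelli groups satisfy the Kadison–Kaplansky conjecture.

### Previous results

Whether mapping class groups satisfy the conjecture is a long-standing question [BV, Question 4]. Injectivity is due to Hamenstädt [H] and Kida [Ki], and the full conjecture is known for braid groups [Sc]. Nishikawa and Petrosyan [NP] proved it for certain quotients of the genus two mapping class group, and noted that it remained open for that group itself. Counterexamples for other groups have recently been announced [O].

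Lafforgue [La2] proved the conjecture for groups with RD acting properly on a uniformly locally finite, weakly geodesic, strongly bolic space. This covers hyperbolic groups [MY] and certain relatively hyperbolic groups [LD]. Behrstock and Minsky [BM] proved RD for mapping class groups. The geometric hypothesis, however, meets an obstruction from Dehn twists: in genus at least three there is no proper semisimple action on a strongly bolic space [HHP2]. Theorem 2 avoids strong bolicity altogether.

*Proof of Corollary 3 and Theorem 1 from Theorem 2.* A hierarchically hyperbolic group $G$ acts properly and coboundedly on an injective space $X$ [HHP1, Theorem A and §1.1], and it has RD [Bo, BHS]. If a normal subgroup of $\Gamma$ with finite quotient $Q$ embeds in $G$, then $\Gamma$ embeds in $G\wr Q$. This group acts properly and coboundedly on $X^Q$ with the maximum metric, which is injective. RD passes to finite products, finite extensions and subgroups [J], so Theorem 2 applies. The statement about idempotents is a standard consequence of surjectivity.

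Mapping class groups of closed or punctured surfaces are hierarchically hyperbolic [BHS]; for them the RD input is [BM]. Those of surfaces with boundary embed in these [FM, §3.6]. ∎

### Method

We construct a proper $G$-manifold with an almost invariant flow that moves everything towards a base point, while expanding volumes of every dimension very slowly relative to its speed. The flow comes from a delay equation on probability measures on $G$. We then use a non-self-adjoint version of Witten's deformation to join the weighted de Rham complex to a Dirac–dual Dirac element. The vector field need not be a gradient, which is why no smoothness of the metric at infinity is required.

The use of Banach representations of small exponential growth, including weighted de Rham complexes, is Lafforgue's [La2]. The Dirac–dual Dirac method is Kasparov's [Ka].

## 2. Reduction to two propositions

Let $G$ act on $X$ as in Theorem 2. Fix $o\in X$ and put $\ell(g)=d(o,go)$. Since $X$ is geodesic, $G$ is finitely generated and quasi-isometric to $X$. We write $C_b^\infty$ for "bounded together with all covariant derivatives". The positive constants $c,C$ may change from line to line.

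**Definition.** For $s>0$, an *$s$-flow* is a triple $(M,V,w)$ with the following properties.

* **(F1)** $M$ is a connected Riemannian manifold with a proper isometric $G$-action. It is the union of a cocompact manifold with boundary and a product half-cylinder on that boundary.
* **(F2)** $V$ is a $C_b^\infty$ vector field, and $g_*V-V$ vanishes at infinity for each $g\in G$.
* **(F3)** $w\ge0$ is smooth, $dw\in C_b^\infty$, $w\ge c\operatorname{dist}(x_0,\cdot)-C$ for some $x_0\in M$, and $|w(gx)-w(x)|\le s\ell(g)$.
* **(F4)** The flow $\varphi_t$ of $V$ satisfies, for all $x\in M$, $t\ge0$ and $j\ge1$,
$$w(\varphi_tx)\le (w(x)-t)_++C,\qquad e^{w(\varphi_tx)-w(x)}\|\Lambda^jT_x\varphi_t\|\le Ce^{-t/2}.$$

**Proposition A.** *An $s$-flow exists for every $s>0$.*

Suppose $\Gamma\le G$ has RD with respect to a length function $\ell'$. For large $m$,
$$A=\{f:(1+\ell')^mf\in\ell^2(\Gamma)\}$$
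is a Banach algebra under convolution, and $A\to C_r^*\Gamma$ induces an isomorphism on K-theory [La1, Proposition 1.2]. Let $A_s=\{f:e^{s\ell}f\in A\}$, which is also a Banach algebra.

Every class in $K_*(A)$ comes from some $K_*(A_s)$, as in [La2, §1.7]. Indeed, approximate an idempotent matrix by a finitely supported matrix $q$. Then $q^2-q$ is small in $A_s$ for small $s$, and functional calculus applies. Here and below, $K_1$ is treated by using loops of idempotents, since $K_0(C(S^1,A))=K_0(A)\oplus K_1(A)$.

Let $C_\tau(M)$ be the algebra of sections of the Clifford bundle vanishing at infinity. It is a proper $G$-algebra. Let $[d_M]\in KK_G(C_\tau(M),\mathbb C)$ be the Dirac element, given by $d+d^*$ on $L^2$ forms [Ka, §4]. Write $j_r$ for reduced descent for $\Gamma$.

**Proposition B.** *Given an $s$-flow, there is $\eta\in KK_G(\mathbb C,C_\tau(M))$ such that $\beta=\eta\otimes[d_M]$ has the following property. For every $\Gamma\le G$ with RD, $j_r(\beta)$ fixes every element in the image of $K_*(A_s)\to K_*(C_r^*\Gamma)$.*

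*Proof of Theorem 2.* Assembly is natural for $KK_\Gamma$-morphisms of coefficients, and is an isomorphism for proper coefficient algebras [CEM]. So the image of $j_r(\beta)$ lies in the image of $\mu_\Gamma$. If $\Gamma$ has RD, each class in $K_*(C_r^*\Gamma)$ is fixed by some such $j_r(\beta)$. This proves surjectivity.

For injectivity, fix any $s$-flow. Proposition B for a finite subgroup $F$ says that $\beta$ restricts to $1$ in the representation ring of $F$. An equivariant KK-class that is invertible over every finite subgroup induces an isomorphism on $K^{\rm top}_*(\Gamma)$ [CEO]. If $\mu_\Gamma(x)=0$, then $\eta_*x=0$ by the result for proper algebras. Hence $\beta_*x=0$, and $x=0$. ∎

We prove Proposition A in Sections 3–4 and Proposition B in Sections 5–6.

## 3. A delay equation

In Sections 3–4, Hilbert spaces are real and their norms are written $|\cdot|$. We measure distances to $v\in G$ using the point $vo$, and put $B(x,\rho)=\{v\in G:d(x,v)\le\rho\}$.

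### Barycentres and constants

Put $d_x=d(x,\cdot)$. Let $\mathfrak A$ be the affine space of functions $f:X\to\mathbb R$ with $f-d_o$ bounded, with the supremum metric. There is an equivariant 1-Lipschitz map
$$r:\mathfrak A\to X,\qquad r(d_x)=x.$$
On functions satisfying $f(x)+f(y)\ge d(x,y)$, this is Dress's canonical retraction to the injective hull [Lg, Proposition 3.1], which here is $X$. For general $f$, first apply $f\mapsto\max(f,f^*)$, where $f^*(x)=\sup_y(d(x,y)-f(y))$.

For a finitely supported probability measure $\nu$ on $G$, put $f_\nu=\sum_v\nu_vd_v$ and $\operatorname{bar}\nu=r(f_\nu)$. Then
$$d(\operatorname{bar}\nu,x)\le\|f_\nu-d_x\|=f_\nu(x).\tag{1}$$

Choose $R_0$ so that every point of $X$ is within $R_0-1$ of $Go$. Choose $n$ bounding the cardinalities of all $B(x,R_0+1)$. Let $\iota(x)$ be the probability measure proportional to $v\mapsto(R_0-d(x,v))_+$. The map $\iota:X\to\ell^2(G)$ is equivariant and $L$-Lipschitz for some $L$. Put
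$$K_0=18L(R_0+1)+1,\qquad K=\sqrt n\,K_0+1.$$
These constants depend only on the action. Given $s$, fix $R$ with
$$R\ge2R_0+4,\qquad sR\ge K^2+3.\tag{2}$$
Our flow will have speed at least $R/2$ and volume growth exponent at most $(K^2+1)/2$.

### Admissible paths

A path $\nu(t)$, $t\le T$, is *admissible* if
$$\nu(t)=\int_0^\infty e^{-u}\xi(t-u)\,du,$$
where $\xi$ is a piecewise continuous path of probability measures on a finite subset of $G$, equal to a fixed Dirac mass for $t<0$, and
$$\operatorname{supp}\xi(t)\subset B(\operatorname{bar}\nu(t),2R)\quad\text{for }t<T.$$
Thus $\dot\nu=\xi-\nu$. Let $\mathcal S\subset\ell^2(G)$ be the set of all values of admissible paths. It is $G$-invariant.

**Lemma 3.1.** *Along an admissible path, $x(t)=\operatorname{bar}\nu(t)$ is $14R$-Lipschitz and $f_{\nu(t)}(x(t))\le12R$. For $u\ge0$, every $\nu\in\mathcal S$ has mass at most $e^{-u}$ outside $B(\operatorname{bar}\nu,2R+14Ru)$.*

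*Proof.* Write $f_t=f_{\nu(t)}$, and let $S=\sup_t\|f_t-d_{x(t)}\|<\infty$. We have $\dot f_t=f_{\xi(t)}-f_t$ and $\|f_{\xi(t)}-d_{x(t)}\|\le2R$. Hence $x$ is $(S+2R)$-Lipschitz.

By (1), also $\dot f_t(y)\le2R$ for every $y\in X$. Therefore
$$d(x(t),x(t-u))\le f_t(x(t-u))\le S+2Ru.$$
The two estimates together give $d(x(t),x(t-u))\le S\min(u,1)+2Ru$. Consequently
$$f_t(x(t))\le\int_0^\infty e^{-u}\bigl(2R+S\min(u,1)+2Ru\bigr)du=4R+(1-e^{-1})S.$$
Thus $S\le4eR<12R$. The tail estimate follows from the Lipschitz bound and the integral defining $\nu$. ∎

### The vector field

Let $J:\mathfrak A\to\mathfrak A$ move each point a distance $R$ towards $d_o$, stopping if it arrives:
$$Jf=f-\frac{R(f-d_o)}{\max(R,\|f-d_o\|)}.$$
Radial retraction onto a ball is 2-Lipschitz, so $J$ is 3-Lipschitz. Put $I_\nu=B(rJf_\nu,R_0+1)$. This set has at most $n$ elements, and by (1),
$$I_\nu\subset B(\operatorname{bar}\nu,R+R_0+1)\cap B\bigl(o,(f_\nu(o)-R)_++R_0+1\bigr).\tag{3}$$
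We want to solve $\dot\nu=\iota(rJf_\nu)-\nu$. The next lemma gives a smooth substitute on an open set.

**Lemma 3.2.** *There are $R_1,\varepsilon_0>0$ and maps $\psi,\Phi$ from the $\varepsilon_0$-neighbourhood $U$ of $\mathcal S$ in $\ell^2(G)$ to probability measures on $G$, smooth with bounded derivatives of every order, with $\psi$ equivariant, such that whenever $\nu\in\mathcal S$ and $|y-\nu|<\varepsilon_0$:*

(a) *$\operatorname{supp}\psi(y)\subset B(\operatorname{bar}\nu,R_1)$;*

(b) *$\operatorname{supp}\Phi(y)\subset I_\nu$;*

(c) *$|\Phi'(y)(\delta_v-\delta_{v'})|\le K_0$ whenever $d(v,v')\le2R_0+2$;*

(d) *$\Phi'(y)=0$ if $f_\nu(o)\le R-1$;*

(e) *for each $g$, $g^{-1}\Phi(gy)-\Phi(y)\to0$ uniformly as $f_\nu(o)\to\infty$.*

*Proof.* By Lemma 3.1, there are $m_0,R_1>0$ such that every $\nu\in\mathcal S$ has an atom of mass at least $4m_0$, and all its atoms of mass at least $m_0$ lie in $B(\operatorname{bar}\nu,R_1)$. Choose a smooth $\theta\ge0$ equal to $0$ below $2m_0$ and to $1$ above $3m_0$. On the $m_0$-neighbourhood of $\mathcal S$, put
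$$\psi_\gamma(y)=\theta(y_\gamma)\Big/\sum_v\theta(y_v).$$
This gives (a).

Let $\chi(t)=\min(1,(2-t)_+)$. For a radius $R_2$ and $\gamma\in G$, define an affine map $F_\gamma:\ell^2(G)\to\mathfrak A$ by
$$F_\gamma(y)=d_\gamma+\sum_v y_v\,\chi\bigl(d(\gamma,v)/R_2\bigr)(d_v-d_\gamma).$$
The coefficient of $y_v$ is a 3-Lipschitz function of $v$, whatever the value of $R_2$.

Fix a small $\kappa\le1/3$. Using Lemma 3.1, choose $R_2$ large, and then $\varepsilon_0<m_0$ small, so that
$$\|F_\gamma(y)-f_\nu\|\le\kappa\quad\text{if }\nu\in\mathcal S,\ |y-\nu|<2\varepsilon_0,\ \gamma\in B(\operatorname{bar}\nu,R_1).\tag{4}$$
The map $\iota rJF_\gamma$ depends only on the finitely many coordinates in $B(\gamma,2R_2)$. Let $\Phi_\gamma$ be its convolution in those coordinates with a fixed nonnegative radial mollifier of radius $\varepsilon_0$. Set $\Phi=\sum_\gamma\psi_\gamma\Phi_\gamma$.

Properties (b) and (d) follow from (4); in case (d), $\Phi$ is locally equal to $\iota(o)$. For (c), write
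$$\Phi'=\sum_\gamma\psi_\gamma\Phi_\gamma'+\sum_\gamma\psi_\gamma'\cdot(\Phi_\gamma-\iota rJf_\nu).$$
On $\delta_v-\delta_{v'}$, the first sum has norm at most $9L\,d(v,v')$. The second has norm at most $C\kappa$, with $C$ independent of $\kappa$, $R_2$ and $\varepsilon_0$. We take $\kappa\le1/C$.

Finally, $g^{-1}\Phi(gy)$ is given by the same construction with $g^{-1}o$ in place of $o$ in the definition of $J$. For $\|f-d_o\|$ large, this changes $Jf$ by at most $2R\ell(g)/\|f-d_o\|$. This proves (e). ∎

The norm of $\Phi'$ depends on $R$. The next lemma shows that only the bound (c) matters for volume growth. Its proof uses the controllability Gramian of linear control theory. We write $\|\cdot\|_2$ for the Hilbert–Schmidt norm.

**Lemma 3.3.** *Given $C_*>0$, there are $T_0>0$ and $\varepsilon_1\in(0,1/2]$ with the following property. Let $H$ be a Euclidean space of any finite dimension. Let $P(t):\mathbb R^n\to H$, $Q(t):H\to\mathbb R^n$ and $\Xi(t):H\to H$ be measurable in $t\ge0$, with*
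$$\|P\|_2,\|Q\|_2\le C_*,\qquad\|\Xi\|\le\varepsilon_1,\qquad\|Q(t)P(\tau)\|_2\le K\ \text{ for }0\le t-\tau\le T_0.$$
*Then every exterior power of the solution operator of $\dot u=(-1+PQ+\Xi)u$ has norm at most $Ce^{(K^2+1)t/2}$, where $C$ depends only on $C_*$ and $\dim H$.*

*Proof.* Choose $\kappa,T_0>0$ with $\kappa C_*^2+e^{-T_0}C_*^4\le1$, and put $\varepsilon_1=\frac12\sqrt{\kappa/(\kappa+C_*^2)}$. Define
$$\Sigma(t)=\kappa+\int_0^te^{\tau-t}P(\tau)P(\tau)^*\,d\tau,\qquad q_t(u)=\langle\Sigma(t)^{-1}u,u\rangle.$$
Then $\kappa\le\Sigma\le\kappa+C_*^2$ and $\dot\Sigma\ge-\Sigma+PP^*$. Along a solution, with $y=\Sigma^{-1}u$,
$$\frac d{dt}q_t(u)\le-q_t(u)+2\langle y,\Xi u\rangle-|P^*y|^2+2\langle P^*y,Qu\rangle\le|Qu|^2.$$
So the logarithmic derivative of the $q_t$-Gram determinant of independent solutions is at most $\sum_i|Qe_i|^2$, where $(e_i)$ is a $q_t$-orthonormal basis of their span. This is at most
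$$\operatorname{tr}(Q\Sigma Q^*)=\kappa\|Q\|_2^2+\int_0^te^{\tau-t}\|Q(t)P(\tau)\|_2^2\,d\tau\le K^2+1.$$
The forms $q_t$ are uniformly equivalent to the Euclidean one, and the lemma follows. ∎

Fix $T_0$ and $\varepsilon_1$ corresponding to $C_*=\sqrt n\,(2+\sup\|\Phi'\|)$.

## 4. Proof of Proposition A

We now restrict the equation $\dot y=\Phi(y)-y$, up to a small error, to a finite-dimensional manifold.

**Lemma 4.1.** *For every $R_3$ there are an orthogonal representation $\mathcal H=\ell^2(G)\oplus\mathcal H'$ and a smooth equivariant field $\Pi(y)$, $y\in U$, of finite-rank orthogonal projections on $\mathcal H$, such that:*

* *$\Pi(y)$ is a continuous function of $\psi(y)$;*
* *the first two derivatives of $\Pi$ are bounded independently of $R_3$;*
* *$\Pi(y)\delta_v=\delta_v$ if $\nu\in\mathcal S$, $|y-\nu|<\varepsilon_0$ and $v\in B(\operatorname{bar}\nu,R_3)$.*

*Proof.* Let $Z$ be the simplicial complex whose simplices are the subsets of $G$ of diameter at most $2R_1$. The action on $Z$ is proper and cocompact. The map $\psi:U\to Z$ locally takes values in a single closed simplex. By Lück–Oliver [LO, §2], $Z$ carries a $G$-vector bundle $\mathcal R$ each of whose fibres contains the regular representation of the stabilizer.

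After replacing $\mathcal R$ by a sum of copies, there is a compactly supported section $\sigma$ with the following property: for each $\zeta\in Z$, the vectors $\sigma_\gamma(\zeta)=\gamma\sigma(\gamma^{-1}\zeta)$ are independent as $\gamma$ ranges over the vertices whose closed stars contain $\zeta$. At one point $\zeta$, we arrange this by assigning a separate copy of the regular representation to each $G_\zeta$-orbit of such vertices. Independence persists nearby, and a finite direct sum handles all of $Z/G$.

Realize $\mathcal R$ as the range of an equivariant projection field $\Pi_0$ in an orthogonal representation $\mathcal H_0$. By approximation, we may take $\Pi_0$ and $\sigma$ smooth on each closed simplex. These choices do not depend on $R_3$.

Put $B=B(o,R_1+R_3)$ and $\mathcal H'=\mathcal H_0\otimes\mathbb R^B$, with trivial action on $\mathbb R^B$. Define $\Theta(\zeta):\ell^2(G)\to\mathcal H$ by
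$$\Theta(\zeta)\xi=\Bigl(\xi-\sum_\gamma\zeta_\gamma1_{\gamma B}\,\xi,\ \ \sum_\gamma\zeta_\gamma\,\sigma_\gamma(\zeta)\otimes(\gamma^{-1}\xi)|_B\Bigr).$$
The number of summands is bounded independently of $R_3$, so the same holds for the derivatives of $\Theta$. By independence of the $\sigma_\gamma$ and cocompactness, the second component has norm at least $c\,|\sum_\gamma\zeta_\gamma1_{\gamma B}\xi|$. Hence $\Theta$ is bounded below independently of $R_3$. At $\zeta=\psi(y)$, put
$$\Pi=\bigl(1\oplus(\Pi_0\otimes1)\bigr)-\Theta(\Theta^*\Theta)^{-1}\Theta^*.$$
This has finite rank, because $\Theta$ differs from the inclusion of $\ell^2(G)$ by a finite-rank operator. The vectors $\delta_v$ in the statement are orthogonal to the range of $\Theta$. ∎

### The manifold

Let $\varepsilon<\varepsilon_0$ be small. By Lemma 3.1, choose $R_3\ge2R+14RT_0$ so that each $\nu\in\mathcal S$ is within $\varepsilon^2$ of its restriction $\nu^0$ to $B(\operatorname{bar}\nu,R_3)$. **Constants in $O(\cdot)$ below are independent of $\varepsilon$ and $R_3$.**

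Regard $\psi,\Phi,\Pi$ as functions on $\mathcal H$ through the first coordinate. Put $\varrho(z)=\operatorname{dist}(z,\mathcal S)$ and
$$N=\{z\in\mathcal H:\varrho(z)<\varepsilon,\ \Pi(z)z=z\}.$$
On the $\varepsilon$-ball about $\nu\in\mathcal S$, the map $f(z)=(1-\Pi(z))z$ equals $(1-\Pi(z))(z-\nu^0)$. Hence $f'=1-\Pi+O(\varepsilon)$ and $f''=O(1)$. Near $z_0\in N$, the equation $f=0$ is equivalent to $(1-\Pi(z_0))f=0$, and the latter map is a submersion to $\ker\Pi(z_0)$.

It follows that $N$ is a finite-dimensional submanifold with second fundamental form $O(1)$, and that
$$|e^\perp|=O(\varepsilon)|e|\quad\text{for }e\in\operatorname{range}\Pi(z).\tag{5}$$
Here $\top$ and $\perp$ denote tangential and normal components at $z\in N$.

The equivariant map $\psi:N\to Z$ shows that the action on $N$ is proper. The sets $N\cap\{\varrho\le\varepsilon'\}$, $\varepsilon'<\varepsilon$, are cocompact: their points are bounded vectors in a finite-rank bundle over $Z$, and they are closed in $\mathcal H$.

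Define $Y(z)=\Phi(z)-z$ and $V=Y^\top$. On $N$ we have $Y\in\operatorname{range}\Pi$ and $|Y|=O(1)$, so $Y^\perp=O(\varepsilon)$.

### A trapping region

Let $z(t)$ be a trajectory of $V$, and choose $\nu(0)\in\mathcal S$ with $|z(0)-\nu(0)|<\varepsilon$. Define its *shadow* by $\dot\nu=\Phi(z)-\nu$.

As long as $|z-\nu|<\varepsilon$, the shadow continues an admissible path. Indeed, if this holds up to some time, it holds slightly longer by Lemma 3.2(b), (3) and the strict inequality $R+R_0+1<2R$.

Applying (5) to $z-\nu^0$ gives $(z-\nu)^\perp=O(\varepsilon^2)$. Thus
$$\tfrac12\tfrac d{dt}|z-\nu|^2=-|z-\nu|^2-\langle z-\nu,Y^\perp\rangle\le-|z-\nu|^2+O(\varepsilon^3).$$
For small $\varepsilon$, the shadow therefore stays within $\varepsilon$ for all positive time. Moreover, where $\varrho>\varepsilon/4$, the function $\varrho$ decreases along $V$ at rate at least $\varepsilon/8$. By invariance of $\varrho$, the same holds along every $g_*V$.

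We smooth $\varrho$ as follows. Choose $0\le\chi\in C_c^\infty(N)$ whose translates sum to $1$ on $\{\varrho\le3\varepsilon/4\}$. The fields $g_*V$ are uniformly Lipschitz near $\operatorname{supp}\chi$. Mollification there gives a smooth $\varrho_1$, arbitrarily close to $\varrho$, with $d\varrho_1(g_*V)\le-\varepsilon/10$ for all $g$ on the shell $3\varepsilon/8\le\varrho\le5\varepsilon/8$. The invariant function $\tilde\varrho=\sum_g(\chi\varrho_1)\circ g$ then satisfies $d\tilde\varrho(V)\le-\varepsilon/20$ on this shell, because the terms involving $d\chi$ are bounded by a multiple of $\sup|\varrho_1-\varrho|$.

So $\{\tilde\varrho\le\varepsilon/2,\ \varrho<3\varepsilon/4\}$ is a cocompact manifold with boundary, and $V$ points uniformly inward along its boundary. It contains the segments $[\delta_v,\delta_{v'}]$ with $d(v,v')\le R$, since these lie in $\overline{\mathcal S}\cap N$. The segments form a connected invariant set. Let $M_0$ be the component containing them.

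Take a thin invariant exterior collar $\partial M_0\times[0,1]$, with coordinate $h$ and $dh(V)\le-c$. Extend it to $\partial M_0\times[0,\infty)$ to obtain $M$. Across the collar, use invariant cutoffs to interpolate the metric to a product metric and $V$ to $-\partial_h$. This gives (F1), and Lemma 3.2(e) gives (F2).

Extend $\psi|_{M_0}$ to $M$ by composing with a smooth equivariant map into $M_0\cup\text{collar}$ that is independent of $h$ for $h\ge1$. Put
$$w=s\sum_\gamma\psi_\gamma\,\ell(\gamma)+\tilde h,$$
where $\tilde h\ge0$ is smooth, invariant, zero on $M_0$, and equal to $h$ for $h\ge1$. Then (F3) holds; its lower bound follows from the Švarc–Milnor lemma.

### Verification of (F4)

On $\{h\ge1\}$ the flow is isometric and decreases $w$ at unit speed. The collar is crossed in bounded time. So it suffices to treat a trajectory $z(t)$ in $M_0$, with shadow $\nu(t)$.

Put $m(t)=f_{\nu(t)}(o)$. By Lemmas 3.1 and 3.2(a), $w(z(t))-sm(t)$ is uniformly bounded. By (2) and (3),
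$$\dot m\le(m-R)_++R_0+1-m\le-R/2\quad\text{when }m\ge R-1.\tag{6}$$
Since $Y^\perp=O(\varepsilon)$ and the second fundamental form is $O(1)$, the linearized flow satisfies
$$\nabla_tu=-u+(\Phi'(z)u)^\top+O(\varepsilon)u.\tag{7}$$

Enumerate $I_{\nu(t)}=\{v_0,v_1,\dots\}$ using a fixed ordering of $G$. By Lemma 3.2(b),
$$\Phi'(z(t))=P_0(t)Q_0(t),$$
where $P_0$ has columns $\delta_{v_i}-\delta_{v_0}$ and $Q_0$ has rows $\Phi'_{v_i}$, padded with zeros to size $n$. Lemma 3.2(c) gives $\|Q_0(t)P_0(\tau)\|_2\le\sqrt n\,K_0$ for all $t,\tau$.

Trivialize $TN$ along the trajectory by parallel transport. Then (7) has the form of Lemma 3.3, with $P$ the tangential part of $P_0$ and $Q$ the restriction of $Q_0$.

By Lemma 3.1 and the choice of $R_3$, a column $e$ of $P_0(\tau)$ lies in the range of $\Pi(z(t))$ for $\tau\le t\le\tau+T_0$. During this time $e^\perp=O(\varepsilon)$ by (5), and hence $\nabla_te^\top=O(\varepsilon)$. So the parallel transport of $e^\top(\tau)$ differs from $e$ by $O(\varepsilon)$. Therefore
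$$\|Q(t)P(\tau)\|_2\le\sqrt n\,K_0+O(\varepsilon)\qquad(0\le t-\tau\le T_0).$$
Fix $\varepsilon$ so small that this is at most $K$ and the error in (7) has norm at most $\varepsilon_1$. Lemma 3.3 gives $\|\Lambda^jT\varphi_t\|\le Ce^{(K^2+1)t/2}$.

Until $m$ reaches $R-1$, (2) and (6) give
$$w(z(t))-w(z(0))\le C-\tfrac12(K^2+3)t,$$
so both estimates of (F4) hold during that time. Afterwards $m\le R-1$ forever, so $w$ is bounded and $\Phi'=0$. Equation (7) then contracts all tangent vectors at rate at least $1/2$. Composing the estimates for the successive time intervals proves (F4), and with it Proposition A. ∎

## 5. An index for Banach representations

We need a small part of Lafforgue's theory, which we set up directly. Fix $\Gamma$, $A$ and $s$ as in Section 2.

A *cycle* is a Fredholm operator $F:E_0\to E_1$ between complex Banach spaces with representations $\pi_i$ of $\Gamma$, such that $\|\pi_i(g)\|\le Ce^{s\ell(g)}$ and each $\pi_1(g)F-F\pi_0(g)$ is a norm limit of finite-rank operators.

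Let $\mathcal L$ be the algebra of bounded operators on $E_0\oplus E_1$, and $\mathcal K$ the closure of the finite-rank operators. For a Banach algebra $\mathcal B$, let $A(\mathcal B)$ be the convolution algebra of functions $f:\Gamma\to\mathcal B$ with $\|f(\cdot)\|\in A$. The finite-rank operators form a directed union of matrix algebras under corner inclusions. Continuity of K-theory therefore gives $K_*(A(\mathcal K))=K_*(A)$.

The maps $f\mapsto(g\mapsto f(g)\pi_i(g))$ are bounded homomorphisms $A_s\to A(\mathcal L)$, and $F$ intertwines them modulo the ideal $A(\mathcal K)$. Let an idempotent matrix over $A_s$ have images $e_0,e_1$. Then $e_1Fe_0$ is an equivalence from $e_0$ to $e_1$ modulo this ideal. Its relative K-class defines
$$\operatorname{ind}F:K_*(A_s)\to K_*(A(\mathcal K))=K_*(A).$$
We write $1$ for the natural map $K_*(A_s)\to K_*(A)$. The index has the following properties.

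**(I1)** It is additive under direct sums. It is unchanged by composition with equivariant isomorphisms, and by norm-continuous deformations of $F$ and the $\pi_i(g)$ with a uniform growth bound. An equivariant isomorphism has index $0$, and the cycle $\mathbb C\to0$ has index $1$. These facts follow from the definition.

**(I2)** Suppose $F$ maps a complemented invariant subspace of $E_0$ into one of $E_1$, and induces Fredholm maps on the subspaces and on the quotients. Then its index is the sum of their indices. To see this, write $F$ and the representations as triangular matrices and scale their off-diagonal entries to zero.

**(I3)** Suppose the $E_i$ are Hilbert spaces, the $\pi_i$ are unitary, and $F$ is unitary modulo compact operators. Then $F$ defines $[F]\in KK_\Gamma(\mathbb C,\mathbb C)$, and after mapping to $K_*(C_r^*\Gamma)$, $\operatorname{ind}F$ is the action of $j_r[F]$. Indeed, $A(\mathcal L)$ acts boundedly on $(E_0\oplus E_1)\otimes C_r^*\Gamma$, and $A(\mathcal K)$ acts by compact operators. Our definition becomes the usual index formula for the Kasparov product.

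**(I4)** Suppose two cycles are completions, in spaces of distributions, of the same operator and representations on compactly supported smooth sections. Let $\mathcal L_\cap$ be the Banach algebra of pairs of operators agreeing on the intersection of the completions. Let $\mathcal K_\cap$ be the closure of its finite-rank pairs. If $F$ is invertible and equivariant modulo $\mathcal K_\cap$, then the two indices agree. Indeed, the construction applies to $(\mathcal L_\cap,\mathcal K_\cap)$, and both coordinate projections induce the identity on $K_*(A)$.

## 6. Proof of Proposition B

Let $(M,V,w)$ be an $s$-flow. By (F1), $M$ has bounded geometry. For a large even integer $p$, chosen below, put
$$E^k=e^wW^{k,p}(M;\Lambda^*T^*M\otimes\mathbb C).$$
By (F3), $g$ acts on $E^k$ with norm at most $C_ke^{s\ell(g)}$.

We use two standard facts about analysis in bounded geometry [Ko, Sh]. They hold for any exponent in $(1,\infty)$ and any weight whose differential is $C_b^\infty$.

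* Let $P$ be the Hodge Laplacian $\Delta$ plus a first-order operator with $C_b^\infty$ coefficients. Then $P+\lambda:E^{k+2}\to E^k$ is invertible for large $\lambda$, uniformly over bounded families of coefficients. In particular, elliptic estimates and regularity hold.
* A bundle endomorphism vanishing at infinity is a norm limit of finite-rank maps $E^1\to E^0$. The approximants, obtained by cutting off and averaging over small coordinate cubes, work simultaneously for finitely many exponents and weights.

Let $\alpha$ be the one-form dual to $V$, and let $i_V$ be contraction. Our deformation is
$$D_{a,b}=d+d^*-a\,\alpha\wedge-\,b\,i_V,\qquad0\le a\le b,$$
where $b$ will be large and fixed. Adjoints are formal adjoints for the unweighted metric. The Lie derivative satisfies $L_V^*=-L_V+W$ for a bounded endomorphism $W$. With $\Omega=d\alpha\wedge$, Cartan's formula gives
$$D_{a,b}^2=\Delta-(b-a)L_V+ab|V|^2-a(W+\Omega)-b\,\Omega^*.\tag{8}$$

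### Step 1. The deformation consists of cycles

By (F4), there is $T$ such that, outside a compact set,
$$e^{w(\varphi_Tx)-w(x)}\|\Lambda^jT_x\varphi_T\|\le\tfrac12\quad\text{for all }j\ge0.\tag{9}$$
The case $j=0$ says that points move a definite distance in time $T$. Since $V$ is Lipschitz, $|V|^2\ge c_1>0$ outside a compact set.

On the exterior bundle, consider the metrics $h_0=e^{-2w}\langle\cdot,\cdot\rangle$ and $h=\int_0^T\varphi_t^*h_0\,dt$. They are uniformly equivalent, and $e^{2w}h\in C_b^\infty$. By (9), outside a compact set,
$$L_Vh=\varphi_T^*h_0-h_0\ge3h_0\ge6c_2h$$
for some $c_2>0$. Multiply $h$ in degree $j$ by $\theta^{2j}$, with $\theta$ a large constant. The inequality $L_Vh\ge6c_2h$ is preserved. Since $\Omega^*$ lowers degree, we may thereby assume $\|\Omega^*\|_h\le c_2$.

Choose $p$ so large that $e^{-w}\in L^p$ and $\|\operatorname{div}V\|_\infty/p\le\min(c_2,1/4)$. This is possible because $M$ has at most exponential volume growth.

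For a compactly supported smooth form $\omega$, put $u=h(\omega,\omega)$. Write $P\succeq\kappa$ if, for all such $\omega$,
$$\operatorname{Re}\int h(P\omega,\omega)\,u^{p/2-1}\ge\kappa\int u^{p/2}.$$

First, $\Delta\succeq-C$. Indeed, $\Delta$ is the connection Laplacian of the $h$-metric connection $\nabla^h=\nabla+\frac12h^{-1}\nabla h$, plus lower-order terms with bounded coefficients. Integration by parts gives at least $\int|\nabla^h\omega|_h^2\,u^{p/2-1}$ for the leading term, and this absorbs the first-order terms.

Next, $-2\operatorname{Re}h(L_V\omega,\omega)=(L_Vh)(\omega,\omega)-Vu$. Integrating by parts, for forms supported outside a fixed compact set,
$$-L_V\succeq3c_2-\|\operatorname{div}V\|_\infty/p\ge2c_2.$$
For these forms, (8) gives
$$D_{a,b}^2\succeq bc_2-C+a(bc_1-C)\ge1$$
for all $0\le a\le b$, once $b$ is large. Likewise $\Delta_b:=\Delta-bL_V\succeq1$.

Let $P$ be $D_{a,b}^2$ or $\Delta_b$, and let $\lambda\ge0$. Hölder's inequality, a cutoff and the elliptic estimate give
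$$\|\omega\|_{E^2}\le C_\lambda\bigl(\|(P+\lambda)\omega\|_{E^0}+\|\chi\omega\|_{E^1}\bigr)$$
with $\chi\in C_c^\infty(M)$. So $P+\lambda:E^2\to E^0$ has closed range and finite-dimensional kernel. It is invertible for large $\lambda$. By stability of the semi-Fredholm index, it is Fredholm for all $\lambda\ge0$. By regularity, it is also Fredholm as a map $E^1\to E^{-1}$.

It follows that $D_{a,b}:E^1_{\rm ev}\to E^0_{\rm odd}$ is Fredholm. By (F2) it is a cycle. Hence
$$\operatorname{ind}D_{0,b}=\operatorname{ind}D_{b,b}.\tag{10}$$

### Step 2. The weighted de Rham complex resolves $\mathbb C$

Let $Z^k\subset E^k$ be the closed forms, and $Z^k_+$ those of positive degree. Superscripts always denote Sobolev order. Since $M$ is connected and $e^{-w}\in L^p$, we have $Z^k=\mathbb C\oplus Z_+^k$.

By (F4) and change of variables, $\|\varphi_t^*\|\le Ce^{-t/4}$ on the forms of positive degree in $E^0$. So
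$$H=-\int_0^\infty i_V\varphi_t^*\,dt:Z^0_+\to E^0$$
is bounded, and $dH=1$ by Cartan's formula.

Let $Q=(\Delta+\lambda)^{-1}$, with $\lambda$ large. It commutes with $d$, and a closed form satisfies $\omega=dd^*Q\omega+\lambda Q\omega$. Thus $d$ has bounded right inverses
$$d^*Q+\lambda QH:Z^0_+\to E^1,\qquad d^*Q+\lambda HQ:Z_+^{-1}\to E^0.$$
For $k=0,1$, it follows that $Z^k$ is complemented in $E^k$, and that $d:E^k/Z^k\to Z_+^{k-1}$ is an equivariant isomorphism.

### Step 3. The index of $D_{0,b}$ is $1$

Put $\partial=d^*-b\,i_V$, so that $D_{0,b}=d+\partial$ and $d\partial+\partial d=\Delta_b$. For $0\le t\le1$, consider
$$F_t:E^1_{\rm ev}\oplus Z^0_{\rm odd}\to E^0_{\rm odd}\oplus Z^0_{\rm odd},\qquad F_t(\omega,\zeta)=(\partial\omega+\zeta,\ d\omega-t\zeta).$$
For $t>0$, the equivariant substitution $\zeta=\zeta'+d\omega/t$ makes $F_t$ triangular, with diagonal entries $\partial+d/t$ and $-t$. Rescaling the degrees conjugates $\partial+d/t$ to a multiple of $d+\partial$. So $F_t$ is a cycle with index $\operatorname{ind}D_{0,b}$.

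For $t=0$, filter the source by $0\oplus Z^0_{\rm odd}\subset Z^1_{\rm ev}\oplus Z^0_{\rm odd}$, and the target by $Z^0_{\rm odd}\oplus0\subset E^0_{\rm odd}\oplus0$. The three induced maps are
$$\mathrm{id}_{Z^0_{\rm odd}},\qquad\partial:Z^1_{\rm ev}\to E^0_{\rm odd}/Z^0_{\rm odd},\qquad d:E^1_{\rm ev}/Z^1_{\rm ev}\to Z^0_{\rm odd}.$$
The first and last are equivariant isomorphisms. By Step 2, composing with $d$ identifies the middle one with
$$\Delta_b:Z^1_{\rm ev}\to Z^{-1}_{+,\rm ev}.\tag{11}$$

Now consider $\Delta_b+\lambda:Z^1_{\rm ev}\to Z^{-1}_{\rm ev}$ for $\lambda\ge0$. These maps are restrictions of Fredholm operators to closed subspaces, so they are semi-Fredholm. They are invertible for large $\lambda$, since $\Delta_b$ commutes with $d$. Hence they are all Fredholm. They are cycles because, on closed forms,
$$g\Delta_bg^{-1}-\Delta_b=-b\,d\,i_{g_*V-V}.$$
For large $\lambda$, the invertible cycles $\Delta-tbL_V+\lambda$, $0\le t\le1$, join $\Delta_b+\lambda$ to the equivariant isomorphism $\Delta+\lambda$. So all these cycles have index $0$.

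Removing the summand $\mathbb C$ from the target shows that (11) is a cycle of index $1$. Thus $F_0$ is a cycle of index $1$ by (I2), and $\operatorname{ind}D_{0,b}=1$ by (I1).

### Step 4. Passing to $L^2$

Put $D=D_{b,b}$. It is formally self-adjoint, and it has index $1$ by (10). Choose $0\le\chi\in C_c^\infty(M)$ with $|V|^2+\chi$ bounded away from zero. By (8),
$$P:=D^2+b^2\chi=\Delta+b^2(|V|^2+\chi)-b(W+\Omega+\Omega^*).$$

Consider the three Sobolev scales $E^k$, $W^{k,2}$ and $e^{mw}W^{k,2}$. For a fixed large $m$ and $k\ge0$, the third contains the other two, by Hölder's inequality. In each scale the estimate $\Delta\succeq-C$ holds, with the corresponding weight and exponent. So for large $b$, we have $P\succeq1$ on all of $M$ in each scale.

The continuity argument of Step 1 shows that $P$ is invertible in each scale. By uniqueness in the third, its inverses in the first two agree on common inputs.

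Therefore $DP^{-1}$ and $P^{-1}D$ are compatible right and left parametrices for
$$D:E^1_{\rm ev}\to E^0_{\rm odd}\qquad\text{and}\qquad D:W^{1,2}_{\rm ev}\to L^2_{\rm odd}.$$
Their errors are $b^2\chi P^{-1}$ and $b^2P^{-1}\chi$. These errors, and the operators $gDg^{-1}-D$, lie in $\mathcal K_\cap$ by the second standard fact above. By (I4), the Hilbert space cycle also has index $1$.

### Step 5. Identifying the Kasparov product

Write $\operatorname{cl}(V)=\alpha\wedge+\,i_V$ and $D_t=d+d^*-t\operatorname{cl}(V)$, for $0\le t\le b$. For $f$ continuous on $[-\infty,\infty]$, the resolvent formula and Rellich's lemma show that:

* $f(D_t)$ is norm-continuous in $t$;
* $f(D_t)-f(D_0)$ is locally compact;
* $gf(D_t)g^{-1}-f(D_t)$ is compact.

Hence the operators
$$D(1+D_t^2)^{-1/2}=\bigl(D_t-(b-t)\operatorname{cl}(V)\bigr)(1+D_t^2)^{-1/2}$$
form a path of cycles on $L^2$. The path starts at the cycle of Step 4 composed with an equivariant isomorphism, and it ends at $D(1+D^2)^{-1/2}$.

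Since $D$ is Fredholm, a linear homotopy of functions replaces the last operator by $F=f(D)$, where $f$ is odd, continuous, nondecreasing and equal to $\pm1$ outside a small interval disjoint from the essential spectrum. Thus $F$ defines $\beta\in KK_G(\mathbb C,\mathbb C)$. By (I3), $j_r(\beta)$ fixes the image of $K_*(A_s)$. The construction of $\beta$ does not depend on $\Gamma$.

Choose a smooth vector field $V_1$ with $|V_1|\le1$ that equals $V/|V|$ outside a compact set. By (F2), the multiplier $F_1=-\operatorname{cl}(V_1)$ defines $\eta\in KK_G(\mathbb C,C_\tau(M))$. We check the two Connes–Skandalis conditions characterizing the product $\eta\otimes[d_M]$; see [Ka, §2].

The connection condition holds because $F$ differs from $D_0(1+D_0^2)^{-1/2}$ by a locally compact operator.

For positivity, the computation giving (8) shows that $D_0F_1+F_1D_0$ is a bounded endomorphism. Therefore
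$$\Xi=DF_1+F_1D=2b\langle V,V_1\rangle+D_0F_1+F_1D_0$$
is a bounded endomorphism. For large $b$, it is nonnegative outside a compact set. For $\epsilon>0$, put $Q_\lambda=(D^2+\epsilon^2+\lambda^2)^{-1}$. The anticommutator of $F_1$ with $D(D^2+\epsilon^2)^{-1/2}$ equals
$$\frac2\pi\int_0^\infty\bigl(Q_\lambda D\,\Xi\,DQ_\lambda+(\epsilon^2+\lambda^2)Q_\lambda\Xi Q_\lambda\bigr)\,d\lambda.$$
This integral converges in norm. The negative part of $\Xi$ has compact support, so it contributes a compact operator. The anticommutator is therefore nonnegative modulo compact operators.

As $\epsilon\to0$, the operators $D(D^2+\epsilon^2)^{-1/2}$ converge to $F$ in the Calkin algebra. So $FF_1+F_1F\ge0$ there. Hence $\beta=\eta\otimes[d_M]$. This proves Proposition B and completes the proof of Theorem 2. ∎

## References

* **[BHS]** J. Behrstock, M. Hagen, A. Sisto, *Hierarchically hyperbolic spaces II*, Pacific J. Math. 299 (2019).
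* **[BM]** J. Behrstock, Y. Minsky, *Centroids and the rapid decay property in mapping class groups*, J. London Math. Soc. 84 (2011).
* **[Bo]** B. Bowditch, *Embedding median algebras in products of trees*, Geom. Dedicata 170 (2014).
* **[BV]** M. Bridson, K. Vogtmann, *Automorphism groups of free groups, surface groups and free abelian groups*, arXiv:math/0507612.
* **[CEM]** J. Chabert, S. Echterhoff, R. Meyer, *Deux remarques sur l'application de Baum–Connes*, C. R. Acad. Sci. Paris 332 (2001).
* **[CEO]** J. Chabert, S. Echterhoff, H. Oyono-Oyono, *Going-down functors, the Künneth formula, and the Baum–Connes conjecture*, Geom. Funct. Anal. 14 (2004).
* **[FM]** B. Farb, D. Margalit, *A primer on mapping class groups*, Princeton, 2012.
* **[H]** U. Hamenstädt, *Geometry of the mapping class groups I: Boundary amenability*, Invent. Math. 175 (2009).
* **[HHP1]** T. Haettel, N. Hoda, H. Petyt, *Coarse injectivity, hierarchical hyperbolicity, and semihyperbolicity*, Geom. Topol. 27 (2023).
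* **[HHP2]** T. Haettel, N. Hoda, H. Petyt, *$\ell^p$ metrics on cell complexes*; see also [LD, §2.4].
* **[J]** P. Jolissaint, *Rapidly decreasing functions in reduced C\*-algebras of groups*, Trans. Amer. Math. Soc. 317 (1990).
* **[Ka]** G. Kasparov, *Equivariant KK-theory and the Novikov conjecture*, Invent. Math. 91 (1988).
* **[Ki]** Y. Kida, *The mapping class group from the viewpoint of measure equivalence theory*, Mem. Amer. Math. Soc. 196 (2008).
* **[Ko]** Yu. Kordyukov, *$L^p$-theory of elliptic differential operators on manifolds of bounded geometry*, Acta Appl. Math. 23 (1991).
* **[La1]** V. Lafforgue, *A proof of property (RD) for cocompact lattices of SL(3,R) and SL(3,C)*, J. Lie Theory 10 (2000).
* **[La2]** V. Lafforgue, *K-théorie bivariante pour les algèbres de Banach et conjecture de Baum–Connes*, Invent. Math. 149 (2002).
* **[LD]** H. Lajoinie-Dodel, *Strong bolicity and the Baum–Connes conjecture for relatively hyperbolic groups*, arXiv:2512.21169.
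* **[Lg]** U. Lang, *Injective hulls of certain discrete metric spaces and groups*, J. Topol. Anal. 5 (2013).
* **[LO]** W. Lück, B. Oliver, *The completion theorem in K-theory for proper actions of a discrete group*, Topology 40 (2001).
* **[MY]** I. Mineyev, G. Yu, *The Baum–Connes conjecture for hyperbolic groups*, Invent. Math. 149 (2002).
* **[NP]** S. Nishikawa, N. Petrosyan, *Dehn fillings, equivariant homology, and the Baum–Connes conjecture*, arXiv:2509.15070.
* **[O]** OpenAI, *An irrational-trace counterexample to reduced Baum–Connes*, preprint, 2026.
* **[Sc]** T. Schick, *Finite group extensions and the Baum–Connes conjecture*, Geom. Topol. 11 (2007).
* **[Sh]** M. Shubin, *Spectral theory of elliptic operators on non-compact manifolds*, Astérisque 207 (1992).
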